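\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\tw}{\mathrm{tw}}
\newcommand{\bw}{\mathrm{bw}}
\newcommand{\con}[2]{#1\langle #2\rangle}
\newcommand{\head}[1]{\medskip\noindent\textbf{#1}}
\newcommand{\subhead}[1]{\medskip\noindent\emph{#1}}

\title{Subexponential parameterized algorithms for cut problems in minor-free graphs via duality and contraction covering}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Fix a graph $H$. We show that for every $n$-vertex $H$-minor-free graph $G$ and every $k$, one can deterministically compute $2^{O(\sqrt k)}\log^2 n$ vertex sets such that
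\begin{itemize}
\item every set of at most $k$ vertices is contained in one of them, and
\item for each of these sets $A$, \emph{contracting} every component of $G-A$ to a single vertex leaves a graph of treewidth $O(\sqrt k)$.
\end{itemize}
Both dependences on $k$ are optimal. The theorem unites low treewidth pattern covering with contraction decomposition, and it removes the need for kernels in subexponential algorithms for cut problems. On $H$-minor-free graphs it gives deterministic $2^{O(\sqrt k)}n^{O(1)}$-time algorithms for \textsc{Minimum Bisection}, \textsc{Odd Cycle Transversal} and all permutation CSP deletion problems over a fixed domain, with arbitrary costs. It also gives a $2^{O(\sqrt k\log k)}n^{O(1)}$-time algorithm for \textsc{Vertex Multiway Cut} with any number of terminals. The main ingredient is a substitute for planar duality: every $H$-minor-free graph has a dual, with components of bounded genus, in which deletion controls the treewidth of contractions of the original graph.
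\end{abstract}

\section{Introduction}\label{sec:intro}

An $n$-vertex graph that excludes a fixed minor has treewidth $O(\sqrt n)$~\cite{AST}, so many hard problems on such graphs can be solved in time $2^{O(\sqrt n)}$. A long line of research asks when $n$ can be replaced in the exponent by the solution size $k$. Bidimensionality~\cite{DFHT} achieves this whenever a large grid minor decides the instance. Two large families of problems do not meet this condition, and they have been treated by separate methods.

In \emph{pattern problems}, such as \textsc{Directed $k$-Path}, a solution remains valid when the other vertices are deleted. Fomin, Lokshtanov, Marx, Pilipczuk, Pilipczuk and Saurabh~\cite{FLMPPS} showed how to sample, in an apex-minor-free graph, an induced subgraph of treewidth $O(\sqrt k\log k)$ that contains any fixed connected $k$-vertex set with probability $2^{-O(\sqrt k\log^2k)}n^{-O(1)}$. Nederlof~\cite{Nederlof} gave deterministic algorithms for detecting and counting possibly disconnected patterns in planar graphs. Marx, Pilipczuk and Pilipczuk~\cite{MPP} recently gave randomized algorithms for all minor-free classes, based on tree decompositions whose bags contain few vertices of the pattern.

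In \emph{cut problems}, such as \textsc{Odd Cycle Transversal}, \textsc{Multiway Cut} and \textsc{Minimum Bisection}, the validity of a solution depends on everything that remains after its removal. Parts of the graph that avoid the solution cannot be deleted, but they can be contracted. Klein~\cite{Klein} used planar duality to turn Baker's layering~\cite{Baker} into a contraction decomposition, and Demaine, Hajiaghayi and Kawarabayashi~\cite{DHK} extended it to minor-free graphs. The strongest version, due to Bandyapadhyay et al.~\cite{RCD} following~\cite{BLLSX,MMNT}, partitions the vertices into sets $Z_1,\dots,Z_p$ so that contracting $Z_i\setminus Z'$ leaves treewidth $O(p+|Z'|)$. One takes $p\approx\sqrt k$ and guesses the intersection $Z'$ of the solution with some $Z_i$.

This guess costs $n^{O(\sqrt k)}$. The cited works obtain fixed-parameter algorithms only when a kernelization for the particular problem confines the solution to few candidates. For instance, the randomized algorithms of~\cite{BLLSX} have parameter dependence $2^{O(\sqrt k\log k)}$ for \textsc{Odd Cycle Transversal}, $2^{O(\sqrt k\log^4k)}$ for \textsc{Edge Multiway Cut}, $2^{O(r\sqrt k\log k)}$ for \textsc{Vertex Multiway Cut} with $r$ undeletable terminals, and $2^{O(g\sqrt k\log(gk))}$ for \textsc{Group Feedback Vertex Set} over a group of order $g$. Some of the kernels have since been derandomized~\cite{KK}. Still, the method does not cover arbitrary costs, counting, or balance constraints.

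\head{Main result.} For $A\subseteq V(G)$, let $\con GA$ be the graph obtained from $G$ by contracting each component of $G-A$ to one vertex. The following theorem serves both families of problems.

\begin{theorem}\label{thm:main}
Fix a graph $H$. Given an $H$-minor-free graph $G$ on $n\ge2$ vertices and an integer $k\ge1$, one can compute in deterministic time $2^{O(\sqrt k)}n^{O(1)}$ a family $\mathcal A$ of subsets of $V(G)$ such that:
\begin{enumerate}[(P1)]
\item $\con GA$ has treewidth $O(\sqrt k)$ for every $A\in\mathcal A$;
\item every $X\subseteq V(G)$ with $|X|\le k$ is contained in some $A\in\mathcal A$;
\item $|\mathcal A|\le 2^{O(\sqrt k)}\log^2n$.
\end{enumerate}
Moreover, one can sample a member of $\mathcal A$ in polynomial time so that each such $X$ is contained in it with probability at least $2^{-O(\sqrt k)}$.
\end{theorem}

The dependence on $k$ is optimal, with no complexity assumption. For (P1), the set $X$ may induce a grid. For (P3), suppose that the bound in (P1) is $C\sqrt k$, and let $G$ be the $N\times N$ grid with $N=\lceil(C+1)\sqrt k\rceil$. Each $A\in\mathcal A$ then omits at least $\sqrt k$ vertices, so it contains at most a $(1-\sqrt k/N^2)^k=2^{-\Omega(\sqrt k)}$ fraction of the $k$-vertex sets.

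The proof rests on a structural result. In a planar graph, contracting the boundary of a face amounts to deleting a vertex of the dual. We show that, as far as treewidth is concerned, every minor-free graph has objects that behave like faces.

\begin{definition}
A \emph{$c$-dual} of a graph $G$ is a graph $\Gamma$ on at most $|V(G)|$ vertices, together with a set $F_x\subseteq E(G)$ for each $x\in V(\Gamma)$, such that:
\begin{enumerate}[(D1)]
\item every component of $\Gamma$ has Euler genus at most $c$;
\item every vertex of $G$ is incident with edges from at most $c$ of the sets $F_x$;
\item for every $S\subseteq V(\Gamma)$, the set $F_S=\bigcup_{x\in S}F_x$ satisfies $\tw(G/F_S)\le c\,(\tw(\Gamma-S)+1)$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{thm:dual}
For every graph $H$ there is a constant $c$ such that every $H$-minor-free graph has a $c$-dual, and one can be computed in polynomial time.
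\end{theorem}

Theorem~\ref{thm:dual} converts treewidth bounds for deletion on surfaces into treewidth bounds for contraction in minor-free graphs. For example, applying Baker's layering~\cite{Baker,Eppstein} to $\Gamma$ gives the decomposition of~\cite{RCD}, with disjointness of the sets $Z_i$ relaxed to bounded overlap. Indeed, by (D2), sparing one vertex of $G$ from contraction returns at most $c$ vertices to $\Gamma-S$.

\head{Applications.} To use Theorem~\ref{thm:main}, one tries every $A\in\mathcal A$ and looks for a solution inside $A$ by dynamic programming over $\con GA$. A tree decomposition of width $O(\sqrt k)$ can be found in time $2^{O(\sqrt k)}n^{O(1)}$~\cite{RS13}.

\subhead{Permutation constraints.} We use a variant of the permutation CSP deletion problems of Marx, Misra, Neuen and Tale~\cite{MMNT}. A \emph{rigid instance} consists of a graph $G$, a set $L$ of at least two labels, a list of permitted labels for each vertex, and a set of permitted pairs of labels for each edge. Every label is \emph{ordinary} or \emph{exceptional}. The only restriction is that an ordinary label at one end of an edge is compatible with at most one ordinary label at the other end. Each choice of a label for a vertex has an integer \emph{cost}, given in binary, and a nonnegative integer \emph{size}, given in unary. For given $k$ and $s$, a \emph{solution} is a permitted labeling of total size $s$ in which at most $k$ vertices have exceptional labels.

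\begin{corollary}\label{cor:csp}
For a rigid instance $I$ on an $H$-minor-free graph, one can count the solutions, and find one of minimum cost if any exists, in deterministic time $|L|^{O(\sqrt k)}|I|^{O(1)}$.
\end{corollary}

\begin{proof}
For each $A\in\mathcal A$, allow exceptional labels only in $A$. By (P2), every solution survives for some $A$. In a component of $G-A$, the label of one vertex determines all the others. So the component has at most $|L|$ permitted labelings, which we find by propagation. This gives a binary CSP on $\con GA$ with domains of size at most $|L|$. The usual dynamic program solves it, with two counters for the total size and the number of exceptional labels. Counting requires attributing each solution to just one $A$; this is done in Appendix~\ref{app:count}.
\end{proof}

\subhead{Cycle hitting.} Two ordinary labels and an exceptional label ``deleted'' express \textsc{Odd Cycle Transversal}. Taking the elements of a group as ordinary labels expresses \textsc{Group Feedback Vertex Set}. For the edge versions we subdivide every edge, which preserves $K_h$-minor-freeness for $h\ge4$, and allow exceptional labels only on the new vertices.

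\begin{corollary}
On $H$-minor-free graphs, a cheapest solution of size at most $k$ can be found in deterministic time $2^{O(\sqrt k)}n^{O(1)}$ for \textsc{Odd Cycle Transversal} and \textsc{Edge Bipartization}, and $g^{O(\sqrt k)}n^{O(1)}$ for \textsc{Group Feedback Vertex Set} and \textsc{Group Feedback Edge Set} over a group of order $g\ge2$.
\end{corollary}

To our knowledge, the best earlier bound for \textsc{Odd Cycle Transversal} was $2^{O(\sqrt k\log k)}n^{O(1)}$ even on planar graphs without costs~\cite{LSW}.

\subhead{Bisection.} Subdivide every edge. An original vertex is labeled $0$ or $1$ according to its side. A new vertex is labeled $0$ or $1$ if both its neighbors have that label, and otherwise it takes one of the exceptional labels $01$ and $10$. Sizes count the original vertices labeled $1$.

\begin{corollary}
Given an $H$-minor-free graph $G$ and integers $k$ and $s$, one can count in deterministic time $2^{O(\sqrt k)}n^{O(1)}$ the sets of $s$ vertices that have at most $k$ edges to their complement, and find one that minimizes the cost of these edges. In particular, \textsc{Minimum Bisection} can be solved in this time.
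\end{corollary}

A single-exponential algorithm for \textsc{Minimum Bisection} is known on general graphs~\cite{AKW}. We know of no earlier algorithm for minor-free graphs with running time $2^{\sqrt k\,\mathrm{polylog}\,k}n^{O(1)}$.

\subhead{Multiway cuts.} Discard the sets $A$ for which a component of $G-A$ contains two terminals. For the other sets, allow deletions only inside $G[A]$, and treat a contracted component containing a terminal as a terminal. On treewidth $t$, the usual dynamic program has $2^{O(t\log t)}$ states per bag. A state records the deleted vertices, the partition of the others into components, and which components contain a terminal.

\begin{corollary}
On $H$-minor-free graphs, a cheapest vertex or edge multiway cut of size at most $k$ can be found in deterministic time $2^{O(\sqrt k\log k)}n^{O(1)}$, for any number of terminals.
\end{corollary}

\subhead{Patterns.} Since $G[A]$ is a subgraph of $\con GA$, Theorem~\ref{thm:main} contains the theorem of~\cite{FLMPPS} and answers its questions Q1--Q3, on derandomization, disconnected patterns and arbitrary excluded minors. Appendix~\ref{app:balls} answers its question Q4, on covering neighborhoods.

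\head{Outline.} Section~\ref{sec:overview} explains the ideas, and Section~\ref{sec:prelims} states the known results that we use. Section~\ref{sec:tools} develops two tools, and Section~\ref{sec:proof} proves Theorems~\ref{thm:dual} and~\ref{thm:main}. Section~\ref{sec:conc} lists open questions. The appendix treats counting and neighborhoods.

\section{Overview of the proof of Theorem~\ref{thm:main}}\label{sec:overview}

This section is informal. We construct a dual $\Gamma$, map the unknown set $X$ to $O(k)$ vertices of $\Gamma$, and cover these by an induced subgraph of $\Gamma$ of treewidth $O(\sqrt k)$.

\head{Vertices of large degree.} Even in the plane, the ordinary dual violates (D2), since a vertex may lie on many faces. We assign every face to one of its vertices and merge the faces assigned to the same vertex. If each face goes to its first vertex in a suitable order, every vertex sees only a bounded number of merged groups. Merging amounts to contracting stars on a surface, which changes treewidth by at most a constant factor.

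\head{Virtual edges.} A minor-free graph is glued in a tree-like way from pieces that almost embed in surfaces. We let $\Gamma$ be the disjoint union of duals of these pieces. As in~\cite{DHK,RCD}, the difficulty is that a piece has virtual edges, which are absent from $G$. To contract one, we must contract a path through the pieces below it. A vertex deep in the tree could then lie on paths requested by all its ancestors, which would violate (D2).

\head{Halving the load.} Two attachment vertices of a piece are joined by two paths that share only the elements that no such path can avoid. We split the requests evenly between these paths. A similar use of two paths occurs in the work of Boja\'nczyk and Pilipczuk~\cite{BP}; see also~\cite{GG} for the related problem of cycle bases with bounded congestion. An avoidable element now inherits about half of the load, so it can accept a constant amount of new load. An unavoidable element inherits all of it, and we leave it out when we dualize the piece. There may be many unavoidable elements. However, they form a bounded number of chains of cut vertices, so putting them back adds only a constant to the width.

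\head{Covering in the dual.} We give the vertices of $\Gamma$ integer \emph{ranks} and build a tree decomposition in which each bag has $O(4^j\sqrt k)$ vertices of rank $j$. Within a bag, a vertex of rank $j$ can therefore be named by one of $O(4^j\sqrt k)$ colors. We keep all vertices of rank $0$ and guess the colors of the unknown vertices of positive rank. If their ranks sum to $O(\sqrt k)$, there are only $2^{O(\sqrt k)}$ guesses. It thus suffices to find a short list of rankings in which each vertex has average rank $O(1/\sqrt k)$.

\section{Preliminaries}\label{sec:prelims}

\head{Notation.} Hidden constants may depend on the excluded minor. Genus means Euler genus, $\lg$ is the binary logarithm, and $[q]=\{1,\dots,q\}$. For a function $f$ on vertices, $f(U)=\sum_{v\in U}f(v)$. The open and closed neighborhoods of a set $U$ are $N(U)$ and $N[U]$. A simple $N$-vertex graph of genus at most $g$ has at most $3(N+g)$ edges, and at most $2(N+g)$ if it is bipartite. An \emph{apex graph} becomes planar after deleting one vertex. Graphs of genus at most $g$ exclude the apex graph $K_{3,2g+3}$ as a minor.

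\head{Tree decompositions.} We use the standard notion and give the empty graph treewidth $0$. The bags that meet a connected vertex set form a subtree, and pairwise intersecting subtrees have a common node.

For $F\subseteq E(G)$, the \emph{$F$-classes} are the vertex sets of the components of $(V(G),F)$. They are the vertices of $G/F$. Since the classes are connected, $\tw(G/F)\le t$ if and only if $G$ has a tree decomposition in which each bag meets at most $t+1$ classes.

An \emph{adhesion} is the intersection of two adjacent bags. The \emph{torso} of a node is the graph induced by its bag, with every adhesion at this node made into a clique.

\head{The structure theorem.} A graph $T$ is \emph{$a$-almost-embeddable} if there is a set $Q$ of at most $a$ vertices such that $T-Q=T_0\cup T_1\cup\dots\cup T_s$, where $s\le a$ and the following hold. The graph $T_0$ is embedded in a surface of genus at most $a$. The \emph{vortices} $T_1,\dots,T_s$ are vertex-disjoint and are associated with disjoint closed discs in the surface. The disc of $T_i$ meets $T_0$ exactly in $V(T_0)\cap V(T_i)$, and these vertices lie on its boundary. If they are $v_1,\dots,v_m$ in order, then $T_i$ has a path decomposition $(B_1,\dots,B_m)$ of width at most $a$ with $v_j\in B_j$.

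\begin{theorem}[\cite{RS16,GKR}]\label{thm:rs}
For every $H$ there is $a$ such that every $H$-minor-free graph has a tree decomposition with adhesions of size at most $a$ and $a$-almost-embeddable torsos. The decomposition and the almost-embeddings can be computed in polynomial time.
\end{theorem}

\head{Cycle spaces.} Let $U$ be a subspace of $\mathbb F_2^E$, and let $U_Y$ consist of its vectors supported in $Y\subseteq E$. Put
\[
\lambda_U(Y)=\dim U-\dim U_Y-\dim U_{E\setminus Y}.
\]
Each edge of a subcubic tree with leaf set $E$ splits $E$ into parts $Y$ and $E\setminus Y$. The \emph{branchwidth} $\bw(U)$ is the minimum, over such trees, of the largest value $\lambda_U(Y)$; it is $0$ if $|E|\le1$. A dimension count gives $\lambda_U=\lambda_{U^\perp}$. If $U'\subseteq U$ has codimension at most $g$, then $\lambda_U\le\lambda_{U'}+g$, because $U'_Y\subseteq U_Y$ for all $Y$.

The cycle space $\mathcal Z(G)$ of a multigraph $G$ is the orthogonal complement of its cut space. Up to an additive convention, $\bw(\mathcal Z(G))$ is the branchwidth of the cycle matroid of $G$. This equals the branchwidth of $G$ whenever $G$ has a cycle that is not a loop~\cite{HM,MT}. The linear relation between branchwidth and treewidth~\cite{RS10} gives the following.

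\begin{proposition}\label{prop:bw}
For every multigraph $G$, the numbers $\tw(G)+1$ and $\bw(\mathcal Z(G))+1$ are within an absolute constant factor of each other.
\end{proposition}

\head{Triangulated grids.} Let $\Lambda_r$ be the $r\times r$ grid with parallel diagonals added in all its squares, and with one corner of degree two joined by \emph{long edges} to all other boundary vertices.

\begin{theorem}[\cite{FGT}]\label{thm:fgt}
For every apex graph $H$ there is $c_H$ such that every connected $H$-minor-free graph of treewidth at least $c_Hr$ can be turned into $\Lambda_r$ by contracting edges.
\end{theorem}

\section{Auxiliary tools}\label{sec:tools}

\subsection{Bags covered by balls}

The first tool is a standard type of consequence of Theorem~\ref{thm:fgt}.

\begin{lemma}\label{lem:balls}
Fix an apex graph $H$ and an integer $d\ge1$. If an $H$-minor-free graph $G$ has a tree decomposition in which each bag is covered by at most $t$ balls of radius $d$ in $G$, then $\tw(G)=O(t+1)$.
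\end{lemma}

\begin{proof}
Suppose that $\tw(G)\ge c_Hr$ with $r>4d$, so that a component of $G$ contracts to $\Lambda_r$. Let $I$ be the subgrid with both coordinates in $[2d+1,r-2d]$. A path of length at most $2d$ starting in $I$ uses no long edge. Hence a ball of radius $d$ in $\Lambda_r$ meets at most $2d+1$ rows and at most $2d+1$ columns of $I$.

The unions of a row and a column of $I$ are connected and pairwise intersecting, and so are their preimages in $G$. Some bag therefore meets all these preimages. Its image in $\Lambda_r$ meets every row or every column of $I$, and it is covered by $t$ balls of radius $d$. Thus $r-4d\le(2d+1)t$.
\end{proof}

\subsection{Rankings}

We need separators for graphs with vertex costs. Bounds of the following kind are known for planar graphs~\cite{Djidjev} and for minor-free graphs~\cite{MPW}. For completeness we give a proof, which is the argument of Alon, Seymour and Thomas~\cite{AST} with costs added.

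\begin{lemma}\label{lem:sep}
Let $G$ be $K_h$-minor-free, with positive rational vertex costs $\gamma$ and nonnegative rational vertex weights $\mu$. Let $\rho>0$ satisfy $\sum_v\gamma(v)^2\le\rho^2$. In polynomial time one can find a set $Z$ with $\gamma(Z)\le h^2\rho$ such that every component of $G-Z$ has weight at most $\mu(V(G))/2$.
\end{lemma}

\begin{proof}
Call a set \emph{heavy} if its weight exceeds $\mu(V(G))/2$. If no component of $G$ is heavy, take $Z=\emptyset$. Otherwise we maintain a heavy connected set $D$ and disjoint, connected, pairwise adjacent sets $B_1,\dots,B_j$ outside $D$ such that
\[
N(D)\subseteq B_1\cup\dots\cup B_j\qquad\text{and}\qquad\gamma(N(D)\cap B_i)\le h\rho\quad\text{for all }i.
\]
Initially $D$ is the heavy component and $j=0$.

A step starts by discarding every $B_i$ that has no neighbor in $D$. Then $j\le h-2$, as $G$ has no $K_h$ minor. Let $A_i=D\cap N(B_i)$, and let $d_i(v)$ be the least cost of a path in $G[D]$ from $A_i$ to $v$, including both ends. We choose $Y\subseteq D$ with $\gamma(Y)\le h\rho$ as follows.
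\begin{enumerate}[(a)]
\item If some $v\in D$ has $d_i(v)\le\rho$ for all $i$, let $Y$ consist of $v$ and the $j$ corresponding paths.
\item Otherwise, consider $Y_i=\{v\in D: d_i(v)-\gamma(v)\le\theta_i<d_i(v)\}$. For a uniformly random $\theta_i\in[0,\rho]$, its expected cost is at most $\sum_v\gamma(v)^2/\rho\le\rho$. Choose each $\theta_i$ to minimize the cost, and let $Y=\bigcup_iY_i$. On a path in $G[D]$ starting in $A_i$, the first vertex with $d_i>\theta_i$ lies in $Y_i$. Every vertex of $D$ has $d_i>\rho$ for some $i$, so every component of $G[D\setminus Y]$ avoids some $A_i$.
\end{enumerate}
If $G[D\setminus Y]$ has no heavy component, we output $N(D)\cup Y$. Otherwise let $D'$ be that component. In case (a), add $B_{j+1}=Y$ and replace $D$ by $D'$.

In case (b), take $i$ with $D'\cap A_i=\emptyset$. Replace $B_i$ by the component $B_i'$ of $G[B_i\cup(D\setminus D')]$ containing it, and replace $D$ by the component $D''$ of $G[D\setminus B_i']$ containing $D'$. A vertex of $D''$ adjacent to $B_i'$ must lie in $D'$. Since $D'$ has no neighbor in $B_i$, we get $N(D'')\cap B_i'\subseteq Y$, and the invariant holds. Also $\emptyset\ne A_i\subseteq B_i'$. So $D$ shrinks in both cases, and the process ends within $|V(G)|$ steps.
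\end{proof}

\begin{definition}
A \emph{$\kappa$-ranking} of $G$ is a function $r\colon V(G)\to\{0,1,2,\dots\}$, together with a tree decomposition of $G$ in which every bag $B$ satisfies $\sum_{v\in B}4^{-r(v)}\le\kappa$.
\end{definition}

For the rest of this section, $\ell$ is a positive integer, $\kappa=30h^4\ell$ and $\varepsilon=7680h^4/\ell$.

\begin{lemma}\label{lem:rank}
Let $G$ be $K_h$-minor-free, with positive integer vertex weights $w$ of total $W$. In polynomial time one can find a $\kappa$-ranking $r$ with values at most $\lceil\log_8W\rceil$ such that $\sum_vw(v)r(v)\le\varepsilon W$.
\end{lemma}

\begin{proof}
Let $e(v)=\lfloor\log_8w(v)\rfloor$. For integers $j\ge0$, put
\[
\gamma_j(v)=\min\{1,4^{e(v)-j}\}\qquad\text{and}\qquad m_j(v)=\gamma_j(v)^2.
\]
Then $m_j(v)\le w(v)/8^j$ and $m_j(v)\le16m_{j+1}(v)$. Summing separately over $j\le e(v)$ and $j>e(v)$ gives
\begin{equation}\label{eq:scales}
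\sum_{j\ge0}8^jm_j(v)\le\left(\tfrac87+1\right)8^{e(v)}\le3w(v).
\end{equation}
The \emph{scale} of a vertex set $D$ is the least $j\ge0$ with $m_j(D)\le\ell^2$. It is at most $\lceil\log_8W\rceil$. If the scale is $j>0$, then $m_j(D)>\ell^2/16$.

We assign ranks recursively, starting with one call for each component of $G$. A call receives a connected set $D$ of unranked vertices such that all of $N(D)$ is ranked and $\sum_{v\in N(D)}4^{-r(v)}\le20h^4\ell$. Let $j$ be the scale of $D$. Define costs $\gamma=\gamma_j$ on $D$ and $\gamma=4^{-r}$ on $N(D)$. Their squares sum to at most $\ell^2+20h^4\ell\le(5h^2\ell)^2$.

Apply Lemma~\ref{lem:sep} to $G[N[D]]$ twice. The first weight function is $m_j$ on $D$ and zero elsewhere. The second is $\gamma$ on $N(D)$ and zero elsewhere. The union $Z$ of the two separators has $\gamma(Z)\le10h^4\ell$. It meets $D$, since $D$ is connected and carries all of the first weight. Give each $v\in Z\cap D$ the rank $\max\{0,j-e(v)\}$, so that $4^{-r(v)}=\gamma(v)$. Create the bag $N(D)\cup Z$, whose cost is at most $\kappa$. Recurse on the components $D'$ of $G[D\setminus Z]$ and attach their decompositions below this bag.

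The set $N(D')\setminus Z$ is contained in $N(D)$, and it lies in the same component of $G[N[D]]-Z$ as $D'$. Therefore
\[
\gamma(N(D'))\le\gamma(N(D))/2+\gamma(Z)\le20h^4\ell\qquad\text{and}\qquad m_j(D')\le m_j(D)/2.
\]
So the recursive calls are valid, and we obtain a $\kappa$-ranking.

It remains to bound the weighted sum of ranks. Calls of scale $0$ assign only rank $0$. If a call of scale $j>0$ gives $v$ a rank $i>0$, then
\[
w(v)\,i\le8^{j-i+1}i=8^{j+1}\gamma(v)\cdot i2^{-i}\le4\cdot8^j\gamma(v).
\]
The call thus contributes at most $40h^4\ell\cdot8^j\le(640h^4/\ell)\,8^jm_j(D)$.

Along the calls containing a given vertex, the scale never increases. While it equals $j>0$, the value $m_j(D)$ lies in $(\ell^2/16,\ell^2]$ and drops by a factor of at least two at each step. Hence the vertex is in at most four calls of scale $j$. By~\eqref{eq:scales}, the total contribution is at most $4\cdot(640h^4/\ell)\cdot3W=\varepsilon W$.
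\end{proof}

The multiplicative weights method (see~\cite{AHK}) turns this weighted bound into a bound for each vertex.

\begin{lemma}\label{lem:list}
Let $G$ be $K_h$-minor-free with at most $n$ vertices, where $n\ge2$. In time polynomial in $n$ and $\ell$ one can find $\kappa$-rankings $r_1,\dots,r_q$ with values at most $R=\lceil\log_8(2n)\rceil$, where $q=O(\ell\log^2n)$ is a power of two, such that $\sum_{i=1}^qr_i(v)\le4\varepsilon q$ for every vertex $v$.
\end{lemma}

\begin{proof}
We may assume that $V=V(G)$ is nonempty. Let $q$ be the least power of two with $q\ge\ell R\lg n$, and start with $y_1\equiv1$. In round $i$, obtain $r_i$ from Lemma~\ref{lem:rank} with the weights $\lceil ny_i(v)/y_i(V)\rceil$, whose total is at most $2n$. Then $\sum_vy_i(v)r_i(v)\le2\varepsilon y_i(V)$. Set $y_{i+1}(v)=y_i(v)(1+r_i(v)/R)$. Since $2^x\le1+x$ on $[0,1]$,
\[
2^{\sum_ir_i(v)/R}\le y_{q+1}(v)\le y_{q+1}(V)\le n\exp(2\varepsilon q/R).
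\]
Hence $\sum_ir_i(v)\le R\lg n+3\varepsilon q\le4\varepsilon q$.
\end{proof}

\section{Proof of the main result}\label{sec:proof}

We construct duals for embedded graphs, then for almost-embeddable graphs, and then for all minor-free graphs. Theorem~\ref{thm:main} is deduced at the end.

\subsection{Duals of embedded graphs}

\begin{lemma}\label{lem:surface}
For every $g$ there is $c$ such that every graph of genus at most $g$ has a $c$-dual, computable in polynomial time, whose vertices are the non-isolated vertices of the graph.
\end{lemma}

\begin{proof}
The disjoint union of $c$-duals of the components is a $c$-dual, and an isolated vertex has the empty dual. So let $G$ be connected with at least one edge. Compute a cellular embedding of $G$ in a surface of genus at most $g$~\cite{Mohar}. Let $G^*$ be the geometric dual, a multigraph whose edges we identify with those of $G$.

\subhead{Assigning faces to vertices.} For nonempty $W\subseteq V(G)$, the \emph{trace} of a face on $W$ is the set of vertices of $W$ on its boundary. We bound the total size of the distinct traces. Choose one face for each trace. The incidence graph between $W$ and these faces has genus at most $g$.

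Traces of size one contribute at most $|W|$. Traces of size two form a simple graph on $W$ of genus at most $g$, so they contribute at most $6(|W|+g)$. If the larger traces contribute $z$, then there are at most $z/3$ of them, and $z\le2(|W|+z/3+g)$ gives $z\le6(|W|+g)$. The total is at most $(13+12g)|W|$. So some vertex of $W$ belongs to at most $13+12g$ distinct traces.

Starting from $W=V(G)$, repeatedly place such a vertex last among $W$ and remove it from $W$. This defines a linear order on $V(G)$. Let $\pi(f)$ be the first vertex, in this order, on the boundary of the face $f$. If $v$ lies on $f$, then $\pi(f)$ is determined by the trace of $f$ on $\{u:u\le v\}$. Hence $\pi$ takes at most $13+12g$ values on the faces incident with $v$.

\subhead{The dual.} Extend $G^*$ to a graph $\widehat G$ by adding the vertices of $G$ and joining every face $f$ to $\pi(f)$. These edges can be drawn inside the faces, so $\widehat G$ embeds in the same surface. They form disjoint stars, one centered at each vertex of $G$, some possibly trivial. Let $\Gamma$ be obtained by contracting these stars. For $x\in V(\Gamma)=V(G)$, let $F_x$ consist of the boundary edges of the faces in $\pi^{-1}(x)$. Then (D1) and (D2) hold.

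For (D3), fix $S\subseteq V(\Gamma)$, and write $F=F_S$ and $t=\tw(\Gamma-S)$. Let $\widehat G'$ be obtained from $\widehat G$ by deleting the stars centered in $S$. It has a tree decomposition whose bags are unions of at most $t+1$ stars, so $\tw(\widehat G')=O(t+1)$ by Lemma~\ref{lem:balls}. Apart from isolated vertices, $G^*-F$ is a subgraph of $\widehat G'$. Thus $\tw(G^*-F)=O(t+1)$.

The cut space of $G^*$ is spanned by the face boundaries of $G$ taken modulo $2$. It is a subspace of $\mathcal Z(G)$, and by Euler's formula its codimension is at most $g$. Project both spaces onto the coordinates $E(G)\setminus F$. The images are the cut space of $G^*-F$ and the cycle space of the multigraph $G/F$, and the codimension is still at most $g$. The two properties of $\lambda$ from Section~\ref{sec:prelims} give
\[
\bw(\mathcal Z(G/F))\le\bw(\mathcal Z(G^*-F))+g.
\]
By Proposition~\ref{prop:bw}, $\tw(G/F)=O(t+1)$.
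\end{proof}

\begin{lemma}\label{lem:almost}
For every $a$ there is $c_0$ such that every subgraph of an $a$-almost-embeddable graph has a $c_0$-dual. It can be computed in polynomial time from the almost-embedding.
\end{lemma}

\begin{proof}
A subgraph becomes $a$-almost-embeddable when its missing vertices are restored as isolated vertices, and isolated vertices contribute nothing to the dual below. So consider an $a$-almost-embeddable graph $T$, with notation as in the definition. Let $G_0$ be obtained from $T_0$ by deleting the vertices that belong to vortices. We claim that the dual of $G_0$ from Lemma~\ref{lem:surface} is also a dual of $T$. Only (D3) needs proof. Fix $S$, and let $F=F_S$ and $t=\tw(G_0/F)$. It suffices to show that $\tw(T/F)=O(t+1)$.

In the disc of each vortex, draw the path $v_1\dots v_m$ and a new vertex adjacent to all of it. This extends $T_0$ to a graph $T_0^+$ of genus at most $a$. No edge of $F$ is incident with a vortex vertex. So deleting from $T_0^+/F$ the at most $a$ balls of radius $1$ around the new vertices leaves $G_0/F$. Add these balls to every bag of an optimal decomposition of $G_0/F$. Lemma~\ref{lem:balls} then gives $\tw(T_0^+/F)=O(t+1)$.

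Take a decomposition of $T_0^+/F$ of this width. In every bag, drop the new vertices, replace each $v_j$ by its vortex bag $B_j$, and add $Q$. A vortex vertex belongs to $B_j$ for an interval of indices $j$, and the corresponding vertices $v_j$ form a path in $T_0^+/F$. Hence the bags containing it form a subtree. We obtain a tree decomposition of $T/F$ of width $O(t+1)$.
\end{proof}

\subsection{Duals of minor-free graphs}

We now prove Theorem~\ref{thm:dual}. Let $G$ be $H$-minor-free. Root the decomposition given by Theorem~\ref{thm:rs}, and denote its bags by $\beta(\nu)$. Let $a\ge1$ and $c_0$ be the constants from Theorem~\ref{thm:rs} and Lemma~\ref{lem:almost}.

\head{Regions.} For a nonempty connected set $C$, let $\nu(C)$ be the topmost node whose bag meets $C$. We define \emph{regions} recursively. Every component of $G$ is a region. The \emph{core} of a region $C$ is $M_C=C\cap\beta(\nu(C))$. The components of $G[C\setminus M_C]$ are again regions, called the \emph{children} of $C$. The cores are nonempty and partition $V(G)$. Disjoint regions are nonadjacent, and a child $D$ of $C$ satisfies $N(D)\subseteq M_C\cup N(C)$.

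\begin{claim}\label{cl:adhesion}
If $D$ is a child of $C$, then $|N(D)|\le a$ and $N(D)$ is a clique in the torso of $\nu(C)$.
\end{claim}

\begin{proof}
We show at the same time, by induction from the top, that $N(C)\subseteq\beta(\nu(C))$. This is trivial for components of $G$. If it holds for $C$, then $N(D)\subseteq\beta(\nu(C))$. Since $D$ avoids this bag, $\nu(D)$ is a proper descendant of $\nu(C)$. Each $u\in N(D)$ shares a bag with a vertex of $D$, and this bag is at or below $\nu(D)$. So $u$ belongs to every bag on the path from $\nu(C)$ to $\nu(D)$. Thus $N(D)$ lies in an adhesion at $\nu(C)$, and also in $\beta(\nu(D))$.
\end{proof}

\head{Critical items.} Let $J_C$ be obtained from $G[C]$ by contracting each child to one vertex. We call its vertices \emph{items}; each is a core vertex or a child. For distinct $u,v\in N(C)$, extend $J_C$ to a connected graph $J_C^{uv}$ by adding $u$ and $v$, each joined to the items in which it has a neighbor. We do not join $u$ to $v$.

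Let $K_C^{uv}$ be the set of items that lie on every $u$--$v$ path in $J_C^{uv}$. An item is \emph{critical} if it belongs to $K_C^{uv}$ for some pair $u,v$. Let $K_C$ be the set of critical items.

For each pair, we fix two $u$--$v$ paths in $J_C^{uv}$ that share no item outside $K_C^{uv}$. To find them, duplicate every item of $K_C^{uv}$. No single vertex now separates $u$ from $v$, so Menger's theorem gives two internally disjoint paths. Identify the duplicates again and shortcut the resulting walks.

The next claim says that critical items are cheap, however many there are.

\begin{claim}\label{cl:chain}
For every tree decomposition of $J_C-K_C$ there is a tree decomposition of $J_C$ in which each bag consists of a subset of an original bag and at most $a^2$ further items.
\end{claim}

\begin{proof}
Fix a pair $u,v$. Let $z_1,\dots,z_m$ be the items of $K_C^{uv}$ in their order on a $u$--$v$ path. We may assume that $m\ge1$, and we put $z_{m+1}=z_m$. If $j\ge i+2$, then $z_i$ and $z_j$ are neither adjacent nor both adjacent to one component of $J_C-K_C^{uv}$, for $i,j\in[m]$. Otherwise there would be a $u$--$v$ walk avoiding $z_{i+1}$. So we can assign each component of $J_C-K_C^{uv}$ to an index $i\in[m]$ such that its neighbors lie in $\{z_i,z_{i+1}\}$.

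Let $J'$ be any induced subgraph of $J_C$, and take a tree decomposition of $J'-K_C^{uv}$. Make $m$ copies of it. Restrict the $i$th copy to the items in components assigned to $i$, and add $\{z_i,z_{i+1}\}\cap V(J')$ to all its bags. Join consecutive copies by one edge each. This is a tree decomposition of $J'$, and every bag has gained at most two items. Restoring the at most $\binom a2$ sets $K_C^{uv}$ one at a time proves the claim.
\end{proof}

\head{The dual.} Let $T_C$ be the graph on $M_C\setminus K_C$ in which two vertices are adjacent if they are adjacent in $G$, or if both belong to $N(D)$ for a \emph{noncritical} child $D$. By Claim~\ref{cl:adhesion}, $T_C$ is a subgraph of a torso. Lemma~\ref{lem:almost} gives a $c_0$-dual $\Gamma_C$ of $T_C$, with sets $F'_x\subseteq E(T_C)$. Let $\Gamma$ be the disjoint union of the graphs $\Gamma_C$. It has at most $|V(G)|$ vertices and satisfies (D1).

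We build the sets $F_x\subseteq E(G)$, which are initially empty, by passing requests down the tree of regions. A \emph{request} $(x,u,v)$ to a region $C$, where $u,v\in N(C)$ are distinct, asks that $F_x$ connect $u$ with $v$. We process each region $C$ after its parent, in two steps.
\begin{enumerate}[(1)]
\item For every $x\in V(\Gamma_C)$ and $uv\in F'_x$, add $uv$ to $F_x$ if it is an edge of $G$. Otherwise send $(x,u,v)$ to one noncritical child $D$ with $u,v\in N(D)$.
\item For every pair $u,v\in N(C)$, divide the requests to $C$ with these ends as evenly as possible between the two fixed paths. Suppose that $(x,u,v)$ receives the path $P$. Add to $F_x$ the edges of $P$ that are not incident with a child; these are edges of $G$. To each child $D$ on $P$, send $(x,u',v')$, where $u',v'\in N(D)$ are its two neighbors on $P$.
\end{enumerate}
By induction from the leaves, every request is fulfilled. Therefore
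\begin{equation}\label{eq:realized}
\text{the ends of every edge of $F'_x$ lie in the same $F_x$-class of $G$.}
\end{equation}

\begin{claim}\label{cl:load}
Every region receives at most $c_1=2(c_0+1)a^2$ requests, counted with multiplicity. Every vertex of $G$ is incident with edges from at most $c_0+c_1$ sets $F_x$.
\end{claim}

\begin{proof}
Components of $G$ receive no requests. Suppose that $C$ receives at most $c_1$, and let $D$ be a child of $C$. If $D$ is critical, it receives nothing in step (1) and at most $c_1$ requests in step (2).

Suppose that $D$ is not critical. Each edge of $T_C$ belongs to at most $c_0$ sets $F'_x$, so step (1) sends at most $c_0a^2$ requests to $D$. For each pair in $N(C)$, the item $D$ lies on at most one of the two paths. It therefore receives at most half of the requests for that pair, rounded up. In total it receives at most $c_0a^2+c_1/2+a^2=c_1$ requests.

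For the second statement, note by induction that every end of a request for $x$ is either an end of an edge of $F'_x$ or an internal vertex of a path given to an earlier request for $x$. Now let $y\in M_C$ be incident with an edge of $F_x$. Then $y$ is incident with an edge of $F'_x$, or it is internal to a path given to a request for $x$. The first alternative requires $x\in V(\Gamma_C)$ and holds for at most $c_0$ values of $x$. In the second alternative the request was sent to $C$, so it holds for at most $c_1$ values of $x$.
\end{proof}

This proves (D2), and it shows that the construction takes polynomial time. It remains to prove (D3).

\begin{claim}
For every $S\subseteq V(\Gamma)$ we have $\tw(G/F_S)\le c_0(\tw(\Gamma-S)+1)+a^3+2a$.
\end{claim}

\begin{proof}
Put $t=c_0(\tw(\Gamma-S)+1)$ and consider a region $C$. By (D3) for $\Gamma_C$ and by~\eqref{eq:realized}, the graph $T_C$ has a tree decomposition in which every bag meets at most $t+1$ of the $F_S$-classes of $G$. Call these bags \emph{original}.

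For each noncritical child $D$, the set $N(D)\cap V(T_C)$ is a clique of $T_C$. Attach the bag $\{D\}\cup(N(D)\cap V(T_C))$ to an original bag containing this clique. This gives a tree decomposition of $J_C-K_C$, and Claim~\ref{cl:chain} turns it into one of $J_C$. In every bag, replace each child $D$ by $N(D)\cap M_C$, and then add $N(C)$. The bags containing a core vertex still form a subtree, because its old subtree meets the subtree of every adjacent child.

The result is a tree decomposition $\mathcal T_C$ of $G[M_C\cup N(C)]$. It has $N(C)$ in every bag, and for each child $D$ it has $N(D)$ in some bag. Each bag consists of a subset of an original bag and at most $a(a^2+1)+a$ further vertices.

For every region $C$ and child $D$, join any node of $\mathcal T_D$ to a node of $\mathcal T_C$ whose bag contains $N(D)$. Join the trees for different components of $G$ arbitrarily. Every edge of $G$ lies in some $G[M_C\cup N(C)]$, so it is covered. A vertex $y\in M_C$ occurs in a subtree of $\mathcal T_C$, and in all bags of $\mathcal T_D$ for those regions $D$ with $y\in N(D)$. For each such $D$, it also occurs in the bag to which $\mathcal T_D$ is attached. So its bags form a subtree, and we have a tree decomposition of $G$. Each bag meets at most $t+1+a^3+2a$ of the $F_S$-classes.
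\end{proof}

Theorem~\ref{thm:dual} follows with $c=c_0+c_1+a^3+2a$.

\subsection{From the dual to the covering family}\label{sec:cover}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $k\le n$. Compute a $c$-dual $\Gamma$ of $G$. By (D1), $\Gamma$ is $K_h$-minor-free for a constant $h$. For $v\in V(G)$, let $\varphi(v)$ be the set of those $x$ for which $v$ is incident with an edge of $F_x$. By (D2), $|\varphi(v)|\le c$.

Apply Lemma~\ref{lem:list} to $\Gamma$ with $\ell=\lceil\sqrt k\rceil$, obtaining $\kappa$-rankings $r_1,\dots,r_q$. Put $p_i(v)=r_i(\varphi(v))$ and $b=\lceil8\varepsilon ck\rceil$. Both $\kappa$ and $b$ are $O(\sqrt k)$. Every $X\subseteq V(G)$ with $|X|\le k$ satisfies
\begin{equation}\label{eq:average}
\frac1q\sum_{i=1}^qp_i(X)\le4\varepsilon ck\le\frac b2.
\end{equation}

\subhead{Colors.} For each $j\in[R]$, introduce $\kappa4^j$ colors of \emph{rank} $j$. Fix $i\in[q]$ and root the tree decomposition of $r_i$. Process the vertices of positive rank by increasing depth of their topmost bags. Give each a color of its rank that is not yet used in its topmost bag. This is possible because a bag has at most $\kappa4^j$ vertices of rank $j$. If two vertices share a bag, then the earlier one lies in the topmost bag of the later one. So no color repeats within a bag.

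A \emph{palette} is a set $P$ of colors whose ranks sum to at most $b$. Writing $\mathrm{rank}(P)$ for this sum, the number of palettes is at most
\[
\sum_P8^{\,b-\mathrm{rank}(P)}\le8^b\prod_{j\ge1}(1+8^{-j})^{\kappa4^j}\le8^b\exp\Bigl(\kappa\sum_{j\ge1}2^{-j}\Bigr)=2^{O(\sqrt k)}.
\]
There are polynomially many colors. So the usual knapsack recurrence lets us list the palettes in polynomial time each, or sample one uniformly.

\subhead{The family.} For $i\in[q]$ and a palette $P$, let $B_{i,P}$ consist of the vertices of $\Gamma$ that, under $r_i$, have rank $0$ or a color in $P$. Let
\[
A_{i,P}=\{v\in V(G):\varphi(v)\subseteq B_{i,P}\},
\]
and let $\mathcal A$ be the family of all these sets. Property (P3) and the running time follow from the bounds on $q$ and on the number of palettes.

A bag has at most $\kappa$ vertices of rank $0$ and at most $b$ vertices with colors in $P$. Hence $\tw(\Gamma[B_{i,P}])\le\kappa+b$. Let $S=V(\Gamma)\setminus B_{i,P}$. Every edge of $F_S$ has both ends outside $A_{i,P}$, so $\con G{A_{i,P}}$ is a minor of $G/F_S$. By (D3), its treewidth is at most $c(\kappa+b+1)$. This is (P1).

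Finally, let $|X|\le k$. Let $P_i(X)$ be the set of colors that occur on $\bigcup_{v\in X}\varphi(v)$ under $r_i$. Its total rank is at most $p_i(X)$, and
\begin{equation}\label{eq:iff}
X\subseteq A_{i,P}\quad\Longleftrightarrow\quad P_i(X)\subseteq P.
\end{equation}
By~\eqref{eq:average}, $P_i(X)$ is a palette for at least half of the indices $i$. This proves (P2). It also shows that a uniformly random pair $(i,P)$ satisfies $X\subseteq A_{i,P}$ with probability at least $2^{-O(\sqrt k)}$.
\end{proof}

\section{Conclusions}\label{sec:conc}

Theorem~\ref{thm:main} reduces a search for $k$ vertices in a minor-free graph to treewidth $O(\sqrt k)$, whenever a connected set that avoids the solution can be summarized by few states. Problems defined through $2$-connected components do not obviously have this property. Several of them, including \textsc{Subset Odd Cycle Transversal}, can be solved in time $n^{O(\sqrt k)}$~\cite{RCD}.

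\medskip\noindent\textbf{Q1.} Can \textsc{Subset Odd Cycle Transversal} be solved on minor-free graphs in time $2^{O(\sqrt k\log k)}n^{O(1)}$?

\medskip
For multiway cuts, the remaining logarithm comes only from the dynamic program.

\medskip\noindent\textbf{Q2.} Can \textsc{Multiway Cut} with arbitrarily many terminals be solved on minor-free graphs in time $2^{O(\sqrt k)}n^{O(1)}$?

\medskip
Our rankings have constants polynomial in $h$, and their construction is elementary. The construction of the dual depends on Theorems~\ref{thm:rs} and~\ref{thm:fgt}.

\medskip\noindent\textbf{Q3.} Does Theorem~\ref{thm:dual} have a proof that avoids the structure theorem?

\appendix
\section{Extensions to counting and to neighborhoods}

\subsection{Counting}\label{app:count}

We complete the proof of Corollary~\ref{cor:csp}, using the notation of Section~\ref{sec:cover}. To each set $X$ of at most $k$ vertices we assign an index $\tau(X)\in[q]$. Start with the interval $[q]$, and repeatedly keep the half on which $\sum_ip_i(X)$ is smaller, preferring the first half in a tie. Let $\tau(X)$ be the index that remains. The average of $p_i(X)$ never increases, so by~\eqref{eq:average} the set $P_{\tau(X)}(X)$ is a palette.

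For fixed $i$, the condition $\tau(X)=i$ is a conjunction of $\lg q$ sign conditions on sums $\sum_{v\in X}\alpha(v)$. Here the coefficients $\alpha(v)$ are known integers of absolute value at most $cRq$.

Let $N(i,P)$ be the number of solutions whose set $X$ of exceptional vertices satisfies $\tau(X)=i$ and $X\subseteq A_{i,P}$. The counting version of the dynamic program on $\con G{A_{i,P}}$ computes $N(i,P)$ if it also records these $\lg q$ sums. This multiplies its running time by
\[
(2kcRq+1)^{O(\log q)}=2^{O((\log k+\log\log n)^2)}\le2^{O(\sqrt k)}n^{O(1)}.
\]
Subsets of palettes are palettes. By~\eqref{eq:iff} and inclusion--exclusion, the number of solutions with $\tau(X)=i$ and $P_i(X)=P$ is
\[
\sum_{P'\subseteq P}(-1)^{|P\setminus P'|}N(i,P').
\]
This sum has at most $2^b$ terms. Adding these numbers over all $i$ and $P$ counts every solution exactly once.

\subsection{Neighborhoods}\label{app:balls}

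Let $N^d[X]$ be the set of vertices at distance at most $d$ from $X$. For $K_{3,h}$-minor-free graphs, the decompositions of~\cite{MPP} have bags with few vertices of $N^d[X]$. We obtain the covering statement asked for in~\cite{FLMPPS}. A grid with a universal vertex shows that excluding an apex graph is necessary.

\begin{theorem}
Fix an apex graph $H$ and an integer $d\ge1$. Given an $H$-minor-free graph $G$ and an integer $k$, one can compute in time $2^{O(\sqrt k)}n^{O(1)}$ a family of $2^{O(\sqrt k)}\log^2n$ sets $A'$ with $\tw(G[A'])=O(\sqrt k)$, such that $N^d[X]$ is contained in one of them whenever $|X|\le k$.
\end{theorem}

\begin{proof}
Given a linear order on $V(G)$, say that $u$ is \emph{weakly $r$-reachable} from $v$ if $u$ is the least vertex on some $v$--$u$ path of length at most $r$. In a minor-free class, one can compute in polynomial time an order in which at most $p=O(1)$ vertices are weakly $(4d+1)$-reachable from each vertex~\cite{Dvorak}.

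Following~\cite{GKS}, let $U_u$ be the set of vertices from which $u$ is weakly $2d$-reachable. Then $G[U_u]$ has radius at most $2d$, and every vertex lies in at most $p$ of these sets. Also $N^d[v]\subseteq U_u$ for $u=\min N^d[v]$.

Two sets \emph{touch} if they intersect or are adjacent. Suppose that $U_u$ touches $U_{u'}$ and $u'<u$. Fix a $u$--$u'$ walk of length at most $4d+1$ that runs first in $U_u$ and then in $U_{u'}$. It shows that $u'$ is weakly $(4d+1)$-reachable from $u$, so each $u$ has at most $p$ such $u'$. Let $W_u$ consist of $u$ and the vertices of these walks. Then $|W_u|=O(1)$.

Apply Theorem~\ref{thm:main} with parameter $k\max_u|W_u|$. For $A\in\mathcal A$, call $u$ \emph{good} if $W_u\subseteq A$, and let $A'$ be the union of the sets $U_u$ over good $u$. Given $X$, some $A$ contains $W_{\min N^d[v]}$ for all $v\in X$, and then $N^d[X]\subseteq A'$.

For good $u$, let $U_u^A$ be the component of $G[U_u\cap A]$ containing $u$. If $u,u'$ are good and $U_u$ touches $U_{u'}$, then the fixed walk lies in $A$, so $U_u^A$ touches $U_{u'}^A$. Take a tree decomposition of $G[A]$ of width $O(\sqrt k)$. Replace each bag by the union of the sets $U_u$ over the good $u$ for which $U_u^A$ meets the bag. Each good $u$ is used on a subtree, and these subtrees intersect whenever the sets $U_u$ touch. So the result is a tree decomposition of $G[A']$. Each bag is covered by $O(\sqrt k)$ balls of radius $2d$ in $G[A']$, and Lemma~\ref{lem:balls} finishes the proof.
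\end{proof}

\end{document}
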